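\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\mco}{\mathcal{O}}
\newcommand{\mcr}{\mathcal{R}}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\Complex}{\mathbb{C}}
\newcommand{\Integers}{\mathbb{Z}}
\newcommand{\Sphere}{\mathbb{S}}

\title[Sharp lower bounds on every sheet]
{Sharp lower bounds for resonance-counting functions on every sheet,
and for star-shaped obstacles in odd dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For any smooth obstacle in $\Real^d$, $d$ even, we show that every nonphysical
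sheet of the logarithmic cover contains at least $cr^d$ resonances of norm less
than $r$ when $r$ is large. The constant $c$ does not depend on the sheet, and
the resonances counted stay a fixed angle away from its edges. A bound of this
order was known for the two sheets adjacent to the physical one. The proof
rests on a sum rule for $\sum\lambda_j^{-d}$, which also covers metric
perturbations. In odd dimensions a variant gives the sharp lower bound $cr^d$
for all strictly star-shaped obstacles if $d\equiv3\pmod 4$, and for the
sufficiently symmetric ones if $d\equiv1\pmod4$.
\end{abstract}

\maketitle

\section{Introduction}

This paper establishes lower bounds of the optimal order $r^d$ for the number of
resonances of compactly supported perturbations of the Laplacian on $\Real^d$.
In even dimensions we extend the main theorem of Christiansen \cite{chsharp}
from the first nonphysical sheets to all of them, and we say where on each sheet
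the resonances can be found. In odd dimensions we obtain the optimal order for
a class of obstacles which, when $d=3$, contains all smooth convex bodies.

Consider first obstacle scattering. By an \emph{obstacle} we mean a nonempty
bounded smooth open set $\mco\subset\Real^d$ for which
$\Real^d\setminus\overline{\mco}$ is connected. Let $P$ be a Dirichlet, Neumann
or Robin realization of $-\Delta$ on $\Real^d\setminus\overline\mco$. The Robin
coefficient may be any smooth real function. The resolvent
$R(\lambda)=(P-\lambda^2)^{-1}$, $0<\arg\lambda<\pi$, continues meromorphically,
between cut-offs, to $\Complex$ for odd $d$ and to the logarithmic cover
$\Lambda$ of $\Complex\setminus\{0\}$ for even $d$. Its poles, listed with
multiplicity, form the set $\mcr$ of resonances. For even $d$ and
$m\in\Integers$ put $\Lambda_m=\{m\pi<\arg\lambda<(m+1)\pi\}$ and
\begin{align*}
n_m(r)&=\#\{\lambda_j\in\mcr\cap\Lambda_m:\ |\lambda_j|<r\},\\
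n_m^\pm(r)&=\#\{\lambda_j\in\mcr\cap\Lambda_m:\ |\lambda_j|<r,\
\pm\cos(d\arg\lambda_j)>0\}.
\end{align*}
The resonances counted by $n_m^-$ make an angle greater than $\pi/(2d)$ with
both edges of $\Lambda_m$. We write $\omega_d$ for the volume of the unit ball.

\begin{thm}\label{thm:obstacle}
Let $d$ be even, let $\mco$ and $P$ be as above, and set
$w=-(2\pi)^{-d}\omega_d\vol(\mco)$. There is a constant $C_0>0$ such that for
every $m\in\Integers\setminus\{0\}$ and some $r_m>0$,
\begin{equation}\label{eq:main}
r^d/C_0\le n_m^-(r)\le n_m(r)\le C_0r^d\qquad\text{for } r\ge r_m .
\end{equation}
Moreover, $\limsup_{r\to\infty}r^{-d}n_m^-(r)\ge|w|$, and
\begin{equation}\label{eq:sumintro}
\sum_{\lambda_j\in\mcr\cap\Lambda_m,\ 1\le|\lambda_j|<r}\lambda_j^{-d}
=d\,w\log r+O(1)\qquad\text{as }r\to\infty .
\end{equation}
\end{thm}

The upper bound $n_m(r)=O(r^d)$ is Vodev's \cite{vodeveven,vodev2}. The lower
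bound $n_{\pm1}(r)\ge r^d/C_0$ is \cite[Theorem 1.1]{chsharp}, and that paper
notes that its method does not appear to reach the other sheets. For $|m|\ge2$
the best earlier result we know for general obstacles is
$\limsup\log n_m(r)/\log r=d$, proved in \cite{chobstacle} with a sign condition
on the Robin coefficient. This leaves open the possibility that
$n_m(r)=o(r^d)$. The localization, the explicit constant and
\eqref{eq:sumintro} do not appear in \cite{chsharp} even for $m=\pm1$.

For Schr\"odinger operators with generic potentials, the maximal order of growth
on every sheet was proved by Christiansen and Hislop \cite{ch-hi2}. Recently
Cunningham \cite{cunningham} showed that generic potentials attain the optimal
upper density on every sheet, and found asymptotics for radial step potentials.
Those results do not concern obstacles or metrics.

Our second theorem covers all the operators of \cite[Theorem 1.2]{chsharp}.

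\begin{thm}\label{thm:metric}
Let $d$ be even and let $(M,g)$ be a smooth connected Riemannian manifold of
dimension $d$, possibly with smooth compact boundary. Suppose $M\setminus K$ is
isometric to $\Real^d\setminus\overline B(0;R_0)$ for some compact $K$. Let
$P=-\Delta_g+V$, $V\in C_c^\infty(M;\Real)$, with Dirichlet or Robin conditions
on $\partial M$, and set
$$w=(2\pi)^{-d}\omega_d\big(\vol K-\vol B(0;R_0)\big).$$
Then \eqref{eq:sumintro} holds for every $m\ne0$. If $w<0$ the other conclusions
of Theorem \ref{thm:obstacle} hold as well, and if $w>0$ they hold with $n_m^+$
in place of $n_m^-$.
\end{thm}

Now let $d\ge3$ be odd, and set
$n_{odd}(r)=\#\{\lambda_j\in\mcr:|\lambda_j|<r\}$. Melrose
\cite{melroseobstacle} proved $n_{odd}(r)=O(r^d)$ for obstacles. The general
lower bound, due to Lax and Phillips \cite{l-p} and Beale \cite{beale}, is of
order $r^{d-1}$. A lower bound $cr^d$ is known for balls \cite{stefanov,zwrp}
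and under trapping assumptions \cite{stefanovqm}. For generic star-shaped
obstacles, Christiansen \cite{chscv} proved
$\limsup\log n_{odd}(r)/\log r=d$. We know of no nontrapping obstacle other than
a ball for which the bound $cr^d$ had been established.

Call $\mco$ \emph{strictly star-shaped} if it is star-shaped with respect to
every point of some open ball. All convex obstacles have this property.

\begin{thm}\label{thm:odd}
Let $d\ge3$ be odd, let $\mco$ be an obstacle, and impose Dirichlet or Neumann
conditions. If $d\equiv1\pmod4$, assume also that
\begin{equation}\label{eq:sym}
\vol\big(\mco\cap(a-\mco)\big)>(2/3)^{d-1}\vol(\mco)
\quad\text{for some }a\in\Real^d .
\end{equation}
\begin{enumerate}
\item[(i)] If $\mco$ is strictly star-shaped, there is a $c>0$ such that
$n_{odd}(r)\ge cr^d$ for all large $r$.
\item[(ii)] Whether or not $\mco$ is star-shaped, the conclusion of {\rm(i)}
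holds for the parallel obstacle $\mco_t=\mco+B(0;t)$ for almost every
sufficiently small $t>0$.
\end{enumerate}
\end{thm}

Condition \eqref{eq:sym} holds for all centrally symmetric obstacles and their
small perturbations. We have not been able to remove it, nor to treat $t=0$ in
(ii). Thus the sharp lower bound for an arbitrary obstacle in odd dimensions is
not proved here.

As in \cite{chobstacle,ch-hi4}, we view the resonances on $\Lambda_m$, $m\ge1$,
as zeros of $f_m=\det(I+m(S-I))$ on the physical sheet, where $S$ is the
scattering matrix. The argument of $f_m$ follows the scattering phase along one
edge of that sheet, and is of lower order along the other. Green's formula
converts this imbalance into \eqref{eq:sumintro}. In odd dimensions the two
edges cancel, so we work in a quadrant. There we need a lower bound for
$|\det S|$ on the imaginary axis, which comes from a quantitative form of the
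monotonicity discovered by Lax and Phillips \cite{l-p}.

Section \ref{s:prelim} contains the estimates on the scattering matrix. Unlike
those of \cite{chsharp}, they require no high-energy bound on the cut-off
resolvent. Section \ref{s:sum} proves the sum rule, Theorem \ref{thm:sum}.
Theorems \ref{thm:obstacle} and \ref{thm:metric} are deduced from it in Section
\ref{s:even}, and Theorem \ref{thm:odd} is proved in Section \ref{s:odd}.

\subsection{Set-up and notation}

A \emph{black-box operator} is one satisfying the hypotheses of Sj\"ostrand and
Zworski \cite{sj-zw}, in the form used in \cite{chsharp}. In particular $P$ is
self-adjoint and bounded below on
$\mathcal H=\mathcal H_{R_0}\oplus L^2(\Real^d\setminus B(0;R_0))$, and agrees
with $-\Delta$ outside $B(0;R_0)$. All the operators above are of this type.

The multiplicity $\mu_R(\lambda)$ of a resonance $\lambda\ne0$ is the rank of
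the residue of the resolvent. We identify $\Lambda_0$ with the upper half plane,
and then $-t$, for $t>0$, stands for $e^{i\pi}t$. The singular values of a
compact operator $B$ are $s_1(B)\ge s_2(B)\ge\cdots$, and $\|B\|_{\tr}$ is their
sum. On $L^2(\Sphere^{d-1})$ we set $(Jh)(\omega)=h(-\omega)$.

The scattering matrix $S(\lambda)=I+A(\lambda)$ is unitary for $\lambda>0$, and
$A$ is meromorphic with values in the trace class. For $m\ge1$ put
$$f_m(\lambda)=\det(I+mA(\lambda)),$$
so that $f_1=\det S$. The scattering phase is a continuous real function $\xi$
with $\det S(\tau)=e^{2\pi i\xi(\tau)}$, $\tau>0$. We say that it obeys the
\emph{Weyl law with constant} $w$ if
\begin{equation}\label{eq:weyl}
\xi(\tau)=w\tau^d+O(\tau^{d-1})\quad\text{as }\tau\to\infty .
\end{equation}
Constants $C$ may differ at each occurrence, but never depend on $m$. Constants
$C_d$ depend on $d$ alone.

\section{Preliminary estimates on the scattering matrix}\label{s:prelim}

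We use the following known facts.

\begin{prop}\label{p:known}
Let $P$ be a black-box operator and $d\ge2$.
\begin{enumerate}
\item[(a)] {\rm(\cite[Proposition 2.1]{pe-zw}, \cite[Theorem 4.26]{dy-zw})}
Let $\chi_1,\chi_2\in C_c^\infty(\Real^d;\Real)$, with $\chi_1=1$ near
$\overline B(0;R_0)$ and $\chi_2=1$ near $\supp\chi_1$. The kernel of
$A(\lambda)$ is
$$A(\lambda;\omega',\omega)=c_d\lambda^{d-2}\int e^{i\lambda x\cdot\omega'}
\big([\Delta,\chi_1]R(\lambda)[\Delta,\chi_2]
e^{-i\lambda\langle\cdot,\omega\rangle}\big)(x)\,dx,$$
where $c_d$ is purely imaginary and $|c_d|=\pi(2\pi)^{-d}$.
\item[(b)] {\rm(\cite[Proposition 2.1]{ch-hi4})} For $\tau>0$ we have
$A(e^{i\pi}\tau)=(-1)^{d+1}JA(\tau)^*J$. The resonances, with their
multiplicities, are invariant under $re^{i\theta}\mapsto re^{i(\pi-\theta)}$.
\item[(c)] {\rm(\cite[Corollary 4.9]{ch-hi4}, \cite[Section 4.4]{dy-zw})} If $d$
is even and $m\ge1$, or if $d$ is odd and $m=1$, then the order of vanishing of
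$f_m$ at $\lambda\in\Lambda_0$ is $\mu_R(e^{im\pi}\lambda)-\mu_R(\lambda)$.
\end{enumerate}
\end{prop}

By (b) and unitarity, $A$ has no poles on the edges of $\Lambda_0$. Since $P$ is
bounded below, there is an $R_1\ge1$ such that every $f_m$ is holomorphic near
$\{\Im\lambda\ge0,\ |\lambda|\ge R_1\}$, and $\mu_R(\lambda)=0$ for
$\lambda\in\Lambda_0$ with $|\lambda|\ge R_1$.

The singular value estimate in the next proof is of a familiar kind
\cite{melroseobstacle,pe-zw,vodeveven}. Part (a) of the lemma is an averaged
version of \cite[Lemma 2.2]{chsharp}. The resolvent hypothesis made there is
replaced by Kolmogorov's inequality for Cauchy transforms.

\begin{lemma}\label{l:bounds}
Let $P$ be a black-box operator and $d\ge2$. For large $r$ and all $m,j\ge1$,
\begin{enumerate}
\item[(a)] $\int_r^{2r}\|A(\tau)\|_{\tr}\,d\tau\le Cr^d$;
\item[(b)] $\int_0^\pi\log_+|f_m(re^{i\theta})|\,d\theta\le C(r+\log m)^d$;
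\item[(c)] $s_j(A(ir))\le\exp\big(Cr-j^{1/(d-1)}/C\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a multi-index $\alpha$ let $h_{k,\alpha}=[\Delta,\chi_k]x^\alpha$, $k=1,2$.
These are compactly supported elements of $\mathcal H$ with
$\|h_{k,\alpha}\|\le C^{1+|\alpha|}$. Set
$F_{\alpha\beta}(\lambda)=\langle R(\lambda)h_{2,\beta},h_{1,\alpha}\rangle$.
Expand the two exponentials in Proposition \ref{p:known}(a), and use that
$[\Delta,\chi_1]$ is formally skew-adjoint. Away from the poles of $R$ this
gives
$$A(\lambda;\omega',\omega)=-c_d\lambda^{d-2}\sum_{\alpha,\beta}
\frac{(i\lambda\omega')^\alpha(-i\lambda\omega)^\beta}{\alpha!\,\beta!}
F_{\alpha\beta}(\lambda).$$
Define
$$\Theta(\lambda)=|\lambda|^{d-2}\sum_{\alpha,\beta}
\frac{|\lambda|^{|\alpha|+|\beta|}e^{|\beta|}}{\alpha!\,\beta!}
|F_{\alpha\beta}(\lambda)|.$$
The polynomials of degree at most $N$ span a space of dimension at most
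$C(1+N)^{d-1}$ on the sphere. This bounds the rank of the sum of the terms with
$|\beta|\le N$. The other terms sum to an operator of norm at most
$Ce^{-N}\Theta(\lambda)$. Hence
\begin{equation}\label{eq:sj}
s_j(A(\lambda))\le C\,\Theta(\lambda)\exp\big(-j^{1/(d-1)}/C\big).
\end{equation}

For large $r$ and $0<\theta<\pi$ the spectral theorem gives
$\|R(re^{i\theta})\|\le1/\sin\theta$, so
$\Theta(re^{i\theta})\le e^{Cr}/\sin\theta$. This proves (c). It also proves
(b), because by \eqref{eq:sj}
$$\log_+|f_m|\le\sum_j\log\big(1+m\,s_j(A)\big)
\le C(1+\log m+\log_+\Theta)^d,$$
and $|\log\sin\theta|^d$ is integrable.

For $\tau>0$, $F_{\alpha\beta}(\tau)$ is the value at $\tau^2+i0$ of the Cauchy
transform of a spectral measure of total variation at most
$C^{1+|\alpha|+|\beta|}$. The Cauchy transform $F$ of a finite complex measure
$\mu$ on $\Real$ satisfies Kolmogorov's inequality
$|\{x:|F(x+i0)|>y\}|\le C\|\mu\|/y$; see \cite{cmr}. Therefore
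$\int_E|F(x+i0)|^{1/2}dx\le C(|E|\,\|\mu\|)^{1/2}$. With $E=[r^2,4r^2]$ and
$x=\tau^2$ we get
$$\int_r^{2r}|F_{\alpha\beta}(\tau)|^{1/2}\,d\tau\le C^{1+|\alpha|+|\beta|}.$$
The square root is subadditive, and $\sum_n(y^n/n!)^{1/2}\le\sqrt2\,e^y$ by the
Cauchy--Schwarz inequality. It follows that
$\int_r^{2r}\Theta(\tau)^{1/2}d\tau\le e^{C'r}$ for some $C'$.

Unitarity gives $s_j(A(\tau))\le2$. Combining this with \eqref{eq:sj} and
$(\log_+y)^{d-1}\le C_d\,y^{1/2}$, we find
$$\|A(\tau)\|_{\tr}\le C\big(1+\log_+\Theta(\tau)\big)^{d-1}
\le Cr^{d-1}+Ce^{-C'r}\Theta(\tau)^{1/2}.$$
Integration over $[r,2r]$ proves (a).
\end{proof}

The next lemma extends to all $m$ an observation made for $m=1$ in
\cite[Lemma 2.3]{chsharp}. The modulus of $f_m$ on the edges was estimated in
\cite{chobstacle}. Here it is the argument that matters.

\begin{lemma}\label{l:edges}
Let $d$ be even, $P$ a black-box operator and $m\ge1$. There are continuous
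functions $g_\pm$ on $(0,\infty)$ with $|g_\pm(\tau)|\le m\|A(\tau)\|_{\tr}$ and
$$f_m(\tau)=e^{2\pi i\xi(\tau)+g_+(\tau)},\qquad
f_m(e^{i\pi}\tau)=e^{g_-(\tau)}.$$
\end{lemma}

\begin{proof}
For $y\ge0$ the operator $I-yA(\tau)^*=(1+y)I-yS(\tau)^*$ is normal, with
spectrum in $\{\Re z\ge1\}$. Its inverse thus has norm at most $1$. So for
$k\ge0$ the function
$$\ell_k(\tau)=-\int_0^k\tr\big(A(\tau)^*(I-yA(\tau)^*)^{-1}\big)\,dy$$
is a continuous logarithm of $\det(I-kA(\tau)^*)$, and
$|\ell_k|\le k\|A\|_{\tr}$. By unitarity and Proposition \ref{p:known}(b),
\begin{align*}
I+mA(\tau)&=S(\tau)\big(I-(m-1)A(\tau)^*\big),\\
I+mA(e^{i\pi}\tau)&=J\big(I-mA(\tau)^*\big)J .
\end{align*}
Take $g_+=\ell_{m-1}$ and $g_-=\ell_m$.
\end{proof}

\section{The sum rule}\label{s:sum}

We start with two results from complex analysis. Let $d\ge2$, and let $f$ be
holomorphic near $\{\Im\lambda\ge0,\ |\lambda|\ge R_1\}$, with no real zeros in
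this set. List its zeros there as $z_j$, with multiplicity, and let $n_f(r)$
count those with $|z_j|<r$. Assume that, for some $H>0$ and all large $r$,
\begin{equation}\label{eq:H1}
\int_0^\pi\log_+|f(re^{i\theta})|\,d\theta\le Hr^d .
\end{equation}
Assume also that for some $w_\pm\in[-H,H]$, continuous branches of the logarithm
satisfy
\begin{equation}\label{eq:H2}
\log f(\pm t)=2\pi i\,w_\pm t^d+e_\pm(t),\qquad
\int_r^{2r}|e_\pm(t)|\,dt=O(r^d).
\end{equation}
We write $u=\log|f|$ and $\vartheta_\pm(t)=\Im\log f(\pm t)$. How large the
radii below must be is allowed to depend on $f$.

The first result uses the half-plane form of Jensen's formula, as in
\cite{ch-hi2,cunningham}.

\begin{lemma}\label{l:jensen}
For large $r$ we have $n_f(r)\le C_dHr^d$ and
$\int_0^\pi|u(re^{i\theta})|\,d\theta\le C_dHr^d$.
\end{lemma}

\begin{proof}
After increasing $R_1$ we may assume that no zero has norm $R_1$. The function
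$\mathcal M(t)=\int_0^\pi u(te^{i\theta})\,d\theta$ is continuous. Off the
discrete set of norms of zeros, the argument principle and the Cauchy--Riemann
equations give
$$t\mathcal M'(t)=2\pi n_f(t)-\vartheta_+(t)+\vartheta_-(t)+\text{const}.$$
Divide by $t$, integrate, and use \eqref{eq:H2}. For large $r$ this gives
$$\Big|\mathcal M(r)-2\pi\int_{R_1}^r n_f(t)\,\frac{dt}t\Big|\le C_dHr^d .$$
Since $\mathcal M(r)\le Hr^d$, we obtain
$n_f(r)\le\int_r^{er}n_f(t)\,dt/t\le C_dHr^d$. Since $n_f\ge0$, we also obtain
$\mathcal M(r)\ge-C_dHr^d$. Now use $|u|=2u_+-u$.
\end{proof}

Fix a smooth nonincreasing function $\eta$ which is $1$ on $(-\infty,1]$ and $0$
on $[2,\infty)$. For $r_2\ge r_1$ set $\psi(t)=\eta(t/r_2)-\eta(t/r_1)$. Then
\begin{equation}\label{eq:psi}
0\le\psi\le1,\quad\supp\psi\subset[r_1,2r_2],\quad|\psi'(t)|\le\frac Ct,\quad
\int\psi(t)\frac{dt}t=\log\frac{r_2}{r_1}.
\end{equation}

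\begin{prop}\label{p:carleman}
Let $r_1$ be large and $r_2\ge r_1$. If $d$ is even, then
\begin{equation}\label{eq:half}
\Big|\sum_{r_1\le|z_j|<r_2}z_j^{-d}-d(w_+-w_-)\log\frac{r_2}{r_1}\Big|\le C_dH .
\end{equation}
If $d$ is odd and $\epsilon_d=(-1)^{(d-1)/2}$, then
\begin{equation}\label{eq:quadrant}
\Big|\sum_{\substack{r_1\le|z_j|<r_2\\ \Re z_j>0}}\Re z_j^{-d}
-d\,w_+\log\frac{r_2}{r_1}
-\frac{\epsilon_d\,d}{2\pi}\int\psi(t)\frac{u(it)}{t^{d+1}}\,dt\Big|\le C_dH .
\end{equation}
\end{prop}

\begin{proof}
For even $d$ let $\Sigma$ be the open upper half plane and
$\phi(\lambda)=\psi(|\lambda|)\lambda^{-d}$. For odd $d$ let $\Sigma$ be the open
first quadrant and $\phi(\lambda)=\psi(|\lambda|)\Re\lambda^{-d}$. With
$\partial_n$ the outward normal derivative, Green's formula reads
\begin{equation}\label{eq:green}
2\pi\sum_{z_j\in\Sigma}\phi(z_j)=\int_\Sigma u\,\Delta\phi
+\int_{\partial\Sigma}(\phi\,\partial_nu-u\,\partial_n\phi).
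\end{equation}
In the odd case $f$ may vanish on the imaginary axis. But $\phi=0$ there, so a
half disc of radius $\delta$ removed around such a zero contributes
$O(\delta|\log\delta|)$, and \eqref{eq:green} remains valid.

As $\lambda^{-d}$ is harmonic, $\Delta\phi$ is a sum of two terms, supported in
$r_k\le|\lambda|\le2r_k$ and bounded by $C_dr_k^{-d-2}$, $k=1,2$. By Lemma
\ref{l:jensen} the area integral is at most $C_dH$ in absolute value. The
function $\psi$ agrees with the indicator function of $[r_1,r_2)$ off the two
intervals $[r_k,2r_k]$. By the same lemma, passing to the sharp cut-off in the
sum costs at most $C_dH$.

On the real half axes in $\partial\Sigma$ we have $\phi(\pm t)=\psi(t)t^{-d}$
and $\partial_nu(\pm t)=\pm\vartheta_\pm'(t)$. By \eqref{eq:H2} and
\eqref{eq:psi},
$$\int\psi\,t^{-d}\vartheta_\pm'\,dt=2\pi d\,w_\pm\log\frac{r_2}{r_1}
-\int(\psi\,t^{-d})'\,\Im e_\pm\,dt .$$
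The last integral is bounded by
$C_d\int_{r_1}^\infty|e_\pm|\,t^{-d-1}dt=O(1/r_1)$. So is the integral of
$u\,\partial_n\phi$ over these half axes, where $u=\Re e_\pm$. This proves
\eqref{eq:half}. For odd $d$, on the imaginary axis we have $\phi=0$ and
$\partial_n\phi(it)=-\epsilon_d\,d\,\psi(t)t^{-d-1}$, which gives
\eqref{eq:quadrant}.
\end{proof}

\begin{thm}\label{thm:sum}
Let $d$ be even and let $P$ be a black-box operator whose scattering phase
satisfies \eqref{eq:weyl}. There is a constant $C_1$ such that for every $m\ne0$
there is an $r_m'$ with the following property. Whenever $r_2\ge r_1\ge r_m'$,
\begin{equation}\label{eq:sum}
\Big|\sum_{\substack{\lambda_j\in\mcr\cap\Lambda_m\\ r_1\le|\lambda_j|<r_2}}
\lambda_j^{-d}-d\,w\log\frac{r_2}{r_1}\Big|\le C_1 ,
\end{equation}
and the sum has at most $C_1r_2^d$ terms.
\end{thm}

\begin{proof}
The symmetry in Proposition \ref{p:known}(b) exchanges $\Lambda_m$ with
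$\Lambda_{-m}$ and conjugates $\lambda^{-d}$. We may therefore assume $m\ge1$.

By Lemma \ref{l:edges}, Lemma \ref{l:bounds}(a) and \eqref{eq:weyl}, the
function $f=f_m$ has no real zeros and satisfies \eqref{eq:H2} with $w_+=w$ and
$w_-=0$. By Lemma \ref{l:bounds}(b) it satisfies \eqref{eq:H1}, once
$r\ge\log m$ is large, with an $H\ge|w|$ which does not depend on $m$. By
Proposition \ref{p:known}(c), the resonances on $\Lambda_m$ of norm at least
$R_1$ are the points $\lambda_j=e^{im\pi}z_j$. Since $d$ is even,
$\lambda_j^{-d}=z_j^{-d}$. Now apply \eqref{eq:half} and Lemma \ref{l:jensen}.
\end{proof}

\subsection{Comparison with earlier methods}

Proposition \ref{p:carleman} is a relative of Carleman's formula and of
Lindel\"of's theorem, which says that $\sum_{|z_j|<r}z_j^{-d}$ is bounded for an
entire function of order $d$ and finite type \cite{levin}. In a sector, the
boundary values add the logarithmic term.

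The proof in \cite{chsharp} applies a Tauberian theorem from \cite{sj-zwlbII} to
a Poisson formula which involves only $\Lambda_{\pm1}$. The proof in
\cite{chobstacle} treats every $f_m$, but uses the size of $|f_m|$ on the
imaginary axis and detects only the order of growth. Theorem \ref{thm:sum}
combines the Weyl term, which drives the first proof, with the functions used in
the second.

For odd $d$ the computation leading to \eqref{eq:half} produces $w_++w_-$
instead of $w_+-w_-$. This vanishes for $f=\det S$, which is why we need
\eqref{eq:quadrant}.

\section{Proof of Theorems \ref{thm:obstacle} and \ref{thm:metric}}
\label{s:even}

Both theorems are special cases of a statement about black-box operators.

\begin{thm}\label{thm:general}
Under the hypotheses of Theorem \ref{thm:sum}, suppose that $\pm w>0$. There is
a $C_0$ such that for every $m\ne0$ and all sufficiently large $r$,
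$$r^d/C_0\le n_m^\pm(r)\le n_m(r)\le C_0r^d .$$
Moreover, $\limsup_{r\to\infty}r^{-d}n_m^\pm(r)\ge|w|$.
\end{thm}

\begin{proof}
By \cite{vodeveven,vodev2}, each $n_m(r)$ is finite, so the upper bound follows
from Theorem \ref{thm:sum}. Take the real part in \eqref{eq:sum}, multiply by
the sign of $w$, and discard the terms which are not positive. For
$r_2\ge r_1\ge r_m'$ this gives
\begin{equation}\label{eq:logdensity}
\int_{[r_1,r_2)}t^{-d}\,dn_m^\pm(t)\ge d|w|\log\frac{r_2}{r_1}-C_1 .
\end{equation}
Define $b>1$ by $d|w|\log b=C_1+1$, and take $r_2=r$ and $r_1=r/b$. The right
side of \eqref{eq:logdensity} is then $1$, and the left side is at most
$(b/r)^dn_m^\pm(r)$. Hence $n_m^\pm(r)\ge b^{-d}r^d$ for $r\ge b\,r_m'$.

If $n_m^\pm(t)\le\gamma t^d$ for all $t\ge r_1$, then integration by parts bounds
the left side of \eqref{eq:logdensity} by $\gamma+d\gamma\log(r_2/r_1)$. Letting
$r_2\to\infty$ shows that $\gamma\ge|w|$.
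\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:obstacle} and \ref{thm:metric}]
These operators have no positive eigenvalues, by Rellich's theorem and unique
continuation. Their scattering phases satisfy \eqref{eq:weyl} with the constants
$w$ given in the two theorems. For obstacles, in dimensions of either parity,
this is the Weyl law of Melrose \cite{melroseweyl} and Robert \cite{robert}. For
general compactly supported perturbations it is due to Christiansen
\cite{chweyl}. (See \cite[Section 2]{chobstacle} for the statement in the
present normalization, with Robin conditions included.) Theorem \ref{thm:sum}
with $r_1$ fixed gives \eqref{eq:sumintro}, and Theorem \ref{thm:general} gives
the remaining assertions.
\end{proof}

\section{Proof of Theorem \ref{thm:odd}}\label{s:odd}

In this section $d\ge3$ is odd and the boundary condition is Dirichlet or
Neumann. To use \eqref{eq:quadrant} we need a lower bound for
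$|\det S(i\sigma)|$. Lax and Phillips \cite{l-p} showed that the eigenvalues of
$A(i\sigma)$ are real and depend monotonically on the obstacle, and hence on
$\sigma$ if the obstacle is star-shaped. Infinitely many of them pass through
$-1$, where the determinant vanishes. We show that they cannot stay near $-1$
for long.

For $h\in L^2(\Sphere^{d-1})$ let
$u_h(x)=\int e^{x\cdot\omega}h(\omega)\,d\omega$, so that $\Delta u_h=u_h$. Let
$U\subset\Real^d$ be bounded and open. In the Dirichlet case set
$$q_U(h)=\inf\big\{\|\nabla v\|_{L^2}^2+\|v\|_{L^2}^2:\
v\in H^1(\Real^d),\ v=u_h\text{ on }U\big\}.$$
In the Neumann case set
$$q_U(h)=\inf\big\{\|p\|_{L^2}^2+\|\dv p\|_{L^2}^2:\
p\in H(\dv;\Real^d),\ p=\nabla u_h\text{ on }U\big\}.$$
Each is the square of a Hilbert quotient norm, and so is a bounded nonnegative
quadratic form in $h$. Define $T_U\ge0$ by $\langle T_Uh,h\rangle=|c_d|\,q_U(h)$.
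Clearly $T_U\le T_{U'}$ if $U\subset U'$.

\begin{lemma}\label{l:energy}
For an obstacle $\mco$ and $\sigma>0$ we have $A(i\sigma)=\pm JT_{\sigma\mco}$.
\end{lemma}

\begin{proof}
The scattering matrix of $\mco$ at $i\sigma$ is that of $\sigma\mco$ at $i$, so
we may take $\sigma=1$. Put $\Omega=\Real^d\setminus\overline\mco$, $u=u_h$ and
$v=\chi_2u+R(i)[\Delta,\chi_2]u$. Then $v\in H^2(\Omega)$ solves $\Delta v=v$,
and has the same Dirichlet, respectively Neumann, data as $u$. By Proposition
\ref{p:known}(a),
$$\langle JA(i)h,h\rangle
=c_d\,i^{d-2}\int_\Omega\overline u\,[\Delta,\chi_1](v-u)\,dx .$$
We have $\int\overline u\,[\Delta,\chi_1]u
=\int_{\Real^d}\overline u\,(\Delta-1)(\chi_1u)=0$. With $n$ the normal pointing
out of $\mco$, Green's formula gives
$$\int_\Omega\overline u\,[\Delta,\chi_1]v
=\int_{\partial\mco}(v\,\partial_n\overline u-\overline u\,\partial_nv)
=\pm\big(\|u\|_{H^1(\mco)}^2+\|v\|_{H^1(\Omega)}^2\big).$$
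The sign is $+$ in the Dirichlet case and $-$ in the Neumann case.

The quantity in parentheses is $q_\mco(h)$. Indeed, in the Dirichlet case glue
$u|_\mco$ to $v$, and in the Neumann case glue $\nabla u|_\mco$ to $\nabla v$.
The result is admissible and has this squared norm. It is the minimizer because,
by $\Delta v=v$, it is orthogonal to every element of $H^1$, respectively
$H(\dv)$, which vanishes on $\mco$. Finally $c_d\,i^{d-2}=\pm|c_d|$ since $d$ is
odd, and the lemma follows by polarization.
\end{proof}

By comparison with a ball, every $T_U$ is of trace class. Let
$a_j(U)=s_j(T_U^{1/2}JT_U^{1/2})$. The nonzero $a_j(U)$ are the absolute values
of the nonzero eigenvalues of $JT_U$. Set
$$\Psi(U)=\sum_j\log\big(1+a_j(U)\big),\qquad
L(U)=\sum_j\log\frac{1+a_j(U)}{|1-a_j(U)|}\in[0,\infty].$$
Lemma \ref{l:energy} gives $|\det S(i\sigma)|\ge\prod_j|1-a_j(\sigma\mco)|$, that
is,
\begin{equation}\label{eq:PsiL}
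\log|\det S(i\sigma)|\ge\Psi(\sigma\mco)-L(\sigma\mco).
\end{equation}

\begin{lemma}\label{l:mono}
The numbers $a_j(U)$ are invariant under translations of $U$ and nondecreasing
in $U$. Moreover:
\begin{enumerate}
\item[(a)] if $U+B(0;\delta)\subset U'$, then
$a_j(U')\ge\big(1+\frac{\delta^2}{d+2}\big)a_j(U)$;
\item[(b)] if $U\subset B(0;r)$ and $r$ is large, then
$a_j(U)\le\exp\big(Cr-j^{1/(d-1)}/C\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $T_{U+y}=e^{y\cdot\omega}T_Ue^{y\cdot\omega}$, so $JT_{U+y}$ is similar
to $JT_U$. This proves translation invariance.

If $T'\ge\kappa T\ge0$, then $\kappa^{1/2}T^{1/2}=ZT'^{1/2}$ for a contraction
$Z$, and so
$$\kappa\,T^{1/2}JT^{1/2}=Z\,T'^{1/2}JT'^{1/2}Z^* .$$
Thus $T_{U'}\ge\kappa T_U$ implies $a_j(U')\ge\kappa\,a_j(U)$. The case
$\kappa=1$ gives monotonicity.

For (a), note that the mean of $u_h$ over $B(x;\delta)$ is $\mu_\delta u_h(x)$,
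where
$$\mu_\delta=\frac1{\omega_d\delta^d}\int_{|y|<\delta}\cosh y_1\,dy
\ge1+\frac{\delta^2}{2(d+2)} .$$
Take a competitor for $q_{U'}(h)$, average its translates over $B(0;\delta)$, and
divide by $\mu_\delta$. The result is a competitor for $q_U(h)$. Averaging does
not increase the norm, so $T_{U'}\ge\mu_\delta^2T_U$, and (a) follows.

For (b) we may take $U=B(0;r)$. Then $T_U$ commutes with $J$, so
$a_j(U)=s_j(T_U)$. Apply Lemmas \ref{l:energy} and \ref{l:bounds}(c) to the unit
ball.
\end{proof}

\begin{lemma}\label{l:loss}
Let $r$ be large and $\rho>0$. Let $U_t\subset B(0;r)$ be open sets, indexed by
a bounded interval $\mathcal I$, with $U_t+B(0;\rho(t'-t))\subset U_{t'}$
whenever $t<t'$. Then
$$\int_{\mathcal I}L(U_t)\,dt\le C\big(\rho^{-1}r^{d-1}+|\mathcal I|\big).$$
\end{lemma}

\begin{proof}
By Lemma \ref{l:mono}(b) there is a $C'$ such that the terms of $L(U_t)$ with
$j>C'r^{d-1}$ have sum at most $C$. Fix any other $j$. By monotonicity there is
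a $t_j\in\overline{\mathcal I}$ with $a_j(U_t)\le1$ for $t<t_j$ and $a_j(U_t)>1$
for $t>t_j$. Put $\kappa(t)=1+\rho^2(t-t_j)^2/(d+2)$. Lemma \ref{l:mono}(a)
gives $a_j(U_t)\le1/\kappa(t)$ for $t<t_j$, and $a_j(U_t)\ge\kappa(t)$ for
$t>t_j$. In both cases
$$\log\frac{1+a_j(U_t)}{|1-a_j(U_t)|}\le\log\frac{\kappa(t)+1}{\kappa(t)-1}
=\log\Big(1+\frac{2(d+2)}{\rho^2(t-t_j)^2}\Big).$$
The integral of the right side over $\Real$ is $C_d/\rho$.
\end{proof}

For $d\equiv3\pmod4$ we shall need only that $\Psi\ge0$. For $d\equiv1\pmod4$ we
need $\Psi$ to exceed the Weyl term. The next proof uses the standard
submodularity of $\log\det$ to compare with balls.

\begin{lemma}\label{l:gain}
If $U=-U$ is bounded and open, then
$$\liminf_{\sigma\to\infty}\sigma^{-d}\Psi(\sigma U)
\ge(3/2)^{d-1}(2\pi)^{1-d}\omega_d\vol(U).$$
\end{lemma}

\begin{proof}
Let $E_x(\omega)=|c_d|^{1/2}e^{x\cdot\omega}$ and
$G_U=\int_U\langle\cdot,E_x\rangle E_x\,dx$. In both the Dirichlet and the
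Neumann case $q_U(h)\ge\int_U|u_h|^2$, so $T_U\ge G_U$. Since $U=-U$, the
operator $T_U$ commutes with $J$. Hence
$\Psi(U)=\log\det(I+T_U)\ge\log\det(I+G_U)$.

Write $B_t=B(0;t)$. The map $t\mapsto G_{U\cap B_t}$ is Lipschitz in the trace
norm. Differentiating $\log\det(I+G_{U\cap B_t})$ in $t$, and using
$G_{U\cap B_t}\le G_{B_t}$, we obtain
\begin{equation}\label{eq:chain}
\log\det(I+G_U)=\int_U\big\langle(I+G_{U\cap B_{|x|}})^{-1}E_x,E_x\big\rangle\,dx
\ge\int_U\varrho(|x|)\,dx .
\end{equation}
Here $\varrho(t)=\langle(I+G_{B_t})^{-1}E_x,E_x\rangle\ge0$ for $|x|=t$, which
depends only on $t$ by rotation invariance.

If $Y$ is a spherical harmonic of degree $l$ and $\nu=l+d/2-1$, then
$u_Y(x)=(2\pi)^{d/2}|x|^{1-d/2}I_\nu(|x|)Y(x/|x|)$, where $I_\nu$ is the modified
Bessel function. So $Y$ is an eigenfunction of $G_{B_t}$ with eigenvalue
$b_l(t)=\pi\int_0^ty^2$, where $y(t)=t^{1/2}I_\nu(t)$. Let $N_l$ be the
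dimension of the space of such $Y$. Then
$$d\,\omega_d\,t^{d-1}\varrho(t)=\frac{d}{dt}\log\det(I+G_{B_t})
=\sum_lN_l\,\frac{b_l'(t)}{1+b_l(t)} .$$
Since $\nu\ge1/2$, we have $y''=(1+(\nu^2-\frac14)t^{-2})\,y\ge y$. Thus
$e^t(y'-y)$ is nondecreasing. It is positive near $0$, so $y'\ge y$. Therefore
$2b_l\le\pi y^2=b_l'$, and $b_l'/(1+b_l)\ge2b_l'/(2+b_l')$.

The function $I_\nu(t)$ decreases in $\nu\ge0$, and Debye's expansion gives
$I_{3t/2}(t)\sim c\,t^{-1/2}e^{\delta t}$ with $c>0$ and
$$\delta=\tfrac{\sqrt{13}}2-\tfrac32\log\tfrac{3+\sqrt{13}}2=0.0106\ldots>0;$$
see \cite[Sections 10.37 and 10.41]{dlmf}. Hence $b_l'(t)\to\infty$ as
$t\to\infty$, uniformly for $\nu\le3t/2$. The sum of the $N_l$ over this range
is asymptotic to $2(3t/2)^{d-1}/(d-1)!$. We conclude that
$$\liminf_{t\to\infty}\varrho(t)\ge\frac{4\,(3/2)^{d-1}}{d!\,\omega_d}.$$
The numbers $\gamma_d=d!\,\omega_d^2(2\pi)^{1-d}$ satisfy $\gamma_1=4$ and
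$\gamma_{d+2}=\frac{d+1}{d+2}\gamma_d$. So
$4/(d!\,\omega_d)\ge(2\pi)^{1-d}\omega_d$ for odd $d$. Apply \eqref{eq:chain} to
$\sigma U$ and use Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:odd}]
We first show that $n_{odd}(r)\ge cr^d$ for large $r$, provided that
\begin{equation}\label{eq:finite}
\int_{\sigma_0}^\infty L(\sigma\mco)\,\sigma^{-d-1}\,d\sigma<\infty
\quad\text{for some }\sigma_0>0 .
\end{equation}
Let $w=-(2\pi)^{-d}\omega_d\vol(\mco)$. There is a $\Phi\ge0$ such that
\begin{equation}\label{eq:Phi}
\Psi(\sigma\mco)\ge\Phi\sigma^d\ \text{ for large }\sigma,\qquad
\epsilon_d\,w+\frac{\Phi}{2\pi}>0 .
\end{equation}
Indeed, if $d\equiv3\pmod4$ then $\epsilon_dw=|w|$, and we take $\Phi=0$. If
$d\equiv1\pmod4$, then $U=(\mco\cap(a-\mco))-a/2$ satisfies $U=-U$, and
$\Psi(\sigma\mco)\ge\Psi(\sigma U)$ by Lemma \ref{l:mono}. By Lemma
\ref{l:gain} and \eqref{eq:sym} we can then take $\Phi>2\pi|w|$.

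The function $f=\det S$ satisfies \eqref{eq:H1} by Lemma \ref{l:bounds}(b). It
satisfies \eqref{eq:H2}, with $w_\pm=\pm w$, by the Weyl law and Proposition
\ref{p:known}(b). From \eqref{eq:psi}, \eqref{eq:PsiL}, \eqref{eq:finite} and
\eqref{eq:Phi} we get, for large $r_1$,
$$\int\psi(t)\,\frac{\log|f(it)|}{t^{d+1}}\,dt\ge\Phi\log\frac{r_2}{r_1}-1 .$$
Multiplying the expression inside the absolute value in \eqref{eq:quadrant} by
$\epsilon_d$, we find
$$\sum_{r_1\le|z_j|<r_2}|z_j|^{-d}
\ge d\Big(\epsilon_d\,w+\frac\Phi{2\pi}\Big)\log\frac{r_2}{r_1}-C .$$
Choose $b>1$ so that the right side is at least $1$ when $r_2/r_1=b$. Then $f$
has at least $(r/b)^d$ zeros of norm less than $r$ in the upper half plane, for
all large $r$. By Proposition \ref{p:known}(c), the points $-z_j$ are resonances
of the same multiplicities. Thus $n_{odd}(r)\ge b^{-d}r^d$.

It remains to verify \eqref{eq:finite}. In case (i), translate $\mco$ so that it
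is star-shaped with respect to every point of $B(0;\rho)$. Then
$\sigma\mco+B(0;\rho(\sigma'-\sigma))\subset\sigma'\mco$ for
$0<\sigma<\sigma'$. Lemma \ref{l:loss} gives
$\int_r^{2r}L(\sigma\mco)\,d\sigma\le Cr^{d-1}$ for large $r$, which implies
\eqref{eq:finite}.

In case (ii), choose $t_0>0$ so small that for $0<t<t_0$ the set $\mco_t$ is an
obstacle and, if $d\equiv1\pmod4$, satisfies \eqref{eq:sym}. For each large
$\sigma$, Lemma \ref{l:loss} applies to $U_t=\sigma\mco_t$ with $\rho=\sigma$
and $r=C\sigma$. It gives
$$\int_0^{t_0}L(\sigma\mco_t)\,dt\le C\sigma^{d-2}.$$
Each $a_j(\sigma\mco_t)$ is monotone in $t$, and is continuous in $\sigma$ by
Lemma \ref{l:energy}. So the integrand is jointly measurable. By Tonelli's
theorem, $\mco_t$ satisfies \eqref{eq:finite} for almost every $t\in(0,t_0)$.
\end{proof}

\end{document}
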